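\documentclass[11pt, leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}

\begin{document}
\title{Initial value problem and phase portrait for the Wheeler--Feynman equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider point charges in $\R^3$ which interact through their retarded and advanced Li\'enard--Wiechert fields. For the time-symmetric equations of Wheeler--Feynman electrodynamics we prove that the positions and velocities of two charges at one instant determine exactly one global solution with given bounds on speed and acceleration, provided that the angular momentum is large compared with $|e_1e_2|/c$. The charges may have any signs and the speeds may be relativistic. The Kepler dichotomy persists: each of these solutions either scatters or is periodic up to a rotation, according to its energy. For any number of like charges with small energy we prove global existence.
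\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}
\noindent We study the equations of motion of $N$ point particles in $\R^3$ with masses $m_i>0$ and charges $e_i\neq0$,
\begin{equation}\label{main}
\frac{d}{dt}\big(m_iU_i(t)\big)=\sum_{j\neq i}\big(\theta_+f^+_{ij}(t)+\theta_-f^-_{ij}(t)\big),\qquad \theta_\pm\geq0,\quad\theta_++\theta_-=1.
\end{equation}
The speed of light equals one. We write $x_i$, $v_i=\dot x_i$, $a_i=\ddot x_i$ for the position, velocity and acceleration, and $U_i=\gamma(v_i)(1,v_i)$ with $\gamma(v)=(1-|v|^2)^{-1/2}$. The terms $f^+_{ij}$ and $f^-_{ij}$ are the Lorentz forces due to the advanced and retarded Li\'enard--Wiechert fields of particle $j$, cf. \eqref{LW}. For $\theta_\pm=1/2$ these are the equations of Fokker, Schwarzschild and Tetrode, on which Wheeler and Feynman based their electrodynamics \cite{Fokker,WF}. For $\theta_+=0$ they are the equations of Synge \cite{Synge}.

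The force at time $t$ depends on the positions, velocities and accelerations of the other particles at past and future times, which are themselves unknown. So it is not clear whether solutions exist, nor whether they are determined by the Newtonian data
\begin{equation}\label{data}
x_i(0)=x_i^0,\qquad v_i(0)=v_i^0.
\end{equation}
By a \emph{$(\nu,K)$-solution}, where $0<\nu<1$ and $K>0$, we mean a collision-free solution $x_i\in C^2(\R;\R^3)$ of \eqref{main} with $|v_i|\leq\nu$ and $|a_i|\leq K$ on $\R$. For $N=2$ we denote
\begin{gather*}
x=x_1-x_2,\quad w=v_1-v_2,\quad r=|x|,\quad \kappa=e_1e_2,\\
M=m_1+m_2,\quad m=\min\{m_1,m_2\},\quad \mu=m_1m_2/M.
\end{gather*}
Our assumptions on the data are as follows.
\begin{itemize}
\item[(1)] $m_1\gamma(v_1^0)+m_2\gamma(v_2^0)\leq m\gamma(\nu)$.
\item[(2)] One of three conditions holds:
\begin{itemize}
\item[(a)] $\theta_\pm=1/2$ and $|x^0\times w^0|\geq1/\delta$,
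\item[(b)] $\kappa>0$ and $|x^0\times w^0|\geq1/\delta$,
\item[(c)] $\kappa>0$ and $|w^0|^2+1/|x^0|\leq\delta$.
\end{itemize}
\end{itemize}
Any subluminal velocities satisfy (1) if $\nu$ is close to one. Condition (2)(a) says that the angular momentum is large compared with $|\kappa|$, and it allows for attraction. Condition (2)(c) allows for head-on motion. We prove three theorems.

\begin{thm}\label{thm:main}
Let $N=2$, $\nu\in(0,1)$ and $K>0$. There exists $\delta>0$ such that for all data which satisfy (1) and (2) the problem \eqref{main}--\eqref{data} has exactly one $(\nu,K)$-solution. All these solutions satisfy one ordinary differential equation $(\ddot x_1,\ddot x_2)=\mathcal A(x_1,x_2,\dot x_1,\dot x_2)$, where $\mathcal A$ is locally Lipschitz on the set of their states.
\end{thm}

For $\theta_\pm=1/2$ the system has a conserved four-momentum $P$, cf. \eqref{P}. A dot between four-vectors denotes the Minkowski product of signature $(+,-,-,-)$.

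\begin{thm}\label{thm:portrait}
If $\delta$ is small enough, the solutions of Theorem \ref{thm:main} behave as follows.
\begin{itemize}
\item[(i)] If $\kappa>0$, then $r\to\infty$ and the velocities converge as $t\to\pm\infty$.
\item[(ii)] If $\kappa<0$ and $P\cdot P\geq M^2$, then $r\to\infty$ as $t\to\pm\infty$.
\item[(iii)] If $\kappa<0$ and $P\cdot P<M^2$, then in a suitable inertial frame there exist $T>0$ and $Q\in SO(3)$ such that $x_i(t+T)=Qx_i(t)$ for all $t\in\R$ and $i=1,2$.
\end{itemize}
\end{thm}

The data of every Kepler ellipse, taken at a large enough scale, lead to case (iii), cf. Remark \ref{rem:kepler}.

\begin{thm}\label{thm:N}
Let $N\geq2$ and let all charges have the same sign. There exists $\varepsilon_0>0$ such that if the Coulomb energy
$$
H=\sum_i\frac{m_i|v_i|^2}{2}+\sum_{i<j}\frac{e_ie_j}{|x_i-x_j|}
$$
of the data is at most $\varepsilon_0$, then \eqref{main}--\eqref{data} has a $(\frac12,1)$-solution. Along it $H(t)\leq\frac32H(0)$. As $t\to\pm\infty$ its velocities converge and all mutual distances tend to infinity.
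\end{thm}

Existence and uniqueness for the Wheeler--Feynman equations is a long-standing open problem, see the accounts in \cite{Driver79,BDD,DH}. Schild \cite{Schild} described circular solutions. For two repelling charges on a line, where the accelerations drop out of the force, Driver \cite{Driver79} proved existence and uniqueness for symmetric motions which start far apart. Also on a line, Bauer \cite{Bauer} proved existence for asymptotic data, and Deckert and Hinrichs \cite{DH} for the data \eqref{data}. In three dimensions Bauer, Deckert and D\"urr \cite{BDD} treated extended charges and solved the equations on bounded time intervals. Gimeno, de la Llave and Yang \cite{GLY} continued hyperbolic orbits of ordinary differential equations under functional perturbations of electrodynamic type. To our knowledge, Theorems \ref{thm:main}--\ref{thm:N} give the first global solutions of the Wheeler--Feynman equations for open sets of data of point charges in $\R^3$, the first uniqueness theorem off the line, and the first proof that non-circular bound orbits exist.

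For purely retarded forces the collinear problem was treated by Driver \cite{Driver69}. Zhdanov \cite{Zhdanov} studied the reduction of retarded two-body equations to instantaneous ones for weakly relativistic motions, and we make no claim of priority in that regime.

The proofs of Theorems \ref{thm:main} and \ref{thm:portrait} have three parts:
\begin{itemize}
\item[(A)] solutions along which the charges stay far apart satisfy a cone condition, so they are determined by their data, cf. Lemma \ref{lem:cone},
\item[(B)] a truncated problem is always solvable, and under (1) and (2) the truncation is never active, cf. Lemma \ref{lem:apriori},
\item[(C)] by (A), each turning point of the radial motion is a center of symmetry, and a bounded motion has two turning points, cf. Lemmas \ref{lem:two} and \ref{lem:osc}.
\end{itemize}

The idea behind (A) is taken from Kalita and Zgliczy\'nski \cite{KZ}. They perturb a gradient ODE by a small linear memory term and, following Dafermos \cite{Dafermos}, regard the history as an additional variable with an exponentially weighted norm. In that norm the history is dominated by the present state in the sense of a cone condition, and the phase portrait of the ODE survives. Exponential weights also underlie the theory of special solutions for small delays, see \cite{Chicone}. In \eqref{main} the memory extends in both directions of time, the delays are unbounded, and the force contains the highest derivative. We deal with this by taking the accelerations as the memory variable and by letting the weight decay in the Sundman time $\int dt/r$. In that time the delays are bounded and the coupling is of order $1/r$. The Kepler problem is not Morse--Smale, so conservation laws and reversibility take over the role that hyperbolicity and transversality play in \cite{KZ}.

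Our results concern weak fields. We do not treat charges which come within a bounded multiple of the classical radius $|\kappa|/m$, attraction with $\theta_+\neq\theta_-$, or uniqueness for $N\geq3$. Two computations are deferred to the end: Appendix 1 contains the law of action and reaction, and Appendix 2 compares the force with that of a uniformly moving charge.

\section{Problem setup and its basic properties.}
We take $N=2$ until Section \ref{sec:N}. The constants $c,C>0$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $\nu$, $K$, the masses and the charges. The norm $|\cdot|$ is always Euclidean, and $\langle\cdot,\cdot\rangle$ is the scalar product of $\R^3$.

\subsection{Forces and symmetries.}
Let $Z_i(t)=(t,x_i(t))$, and let $t^\pm=t_{ij}^\pm(t)$ solve
$$
t^\pm=t\pm|\xi|,\qquad \xi=x_i(t)-x_j(t^\pm).
$$
With the convention $(X\wedge Y)Z=X(Y\cdot Z)-Y(X\cdot Z)$ the forces are, cf. \cite[Section 14.1]{Jackson},
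\begin{equation}\label{LW}
f^\pm_{ij}(t)=\frac{e_ie_j}{|R\cdot\dot Z_j(t')|}\left[\frac{d}{dt'}\,\frac{R\wedge\dot Z_j(t')}{R\cdot\dot Z_j(t')}\right]\dot Z_i(t),\qquad R=Z_i(t)-Z_j(t').
\end{equation}
The derivative is taken with $t$ fixed, and then $t'=t^\pm$. Note that $f^\pm_{ij}\cdot U_i=0$. Solving \eqref{main} for the accelerations we obtain
\begin{equation}\label{acc}
a_i(t)=\sum_{j\neq i}\sum_\pm\theta_\pm\Phi^\pm_{ij}\big(\xi,v_i(t),v_j(t^\pm),a_j(t^\pm)\big).
\end{equation}
Each $\Phi=\Phi_{ij}^\pm$ has the form $\Phi^0(\xi,v,v')+\Phi^1(\xi,v,v')a$. The functions $\Phi^0$ and $\Phi^1$ are smooth for $\xi\neq0$ and $|v|,|v'|<1$, and positively homogeneous in $\xi$ of degrees $-2$ and $-1$, respectively. Moreover $\Phi^0(\xi,0,0)=e_ie_j\xi/(m_i|\xi|^3)$.

The expression $f^\pm_{ij}\,dt$ does not depend on the increasing parameterizations of the world lines. Equation \eqref{main} is invariant under the Poincar\'e maps which preserve the direction of time. The other Poincar\'e maps exchange $\theta_+$ and $\theta_-$. A Poincar\'e map whose linear part is bounded by $C$ takes $(\nu,K)$-solutions to $(\nu',K')$-solutions, with $\nu'<1$ and $K'$ depending only on $\nu,K,C$. It decreases $\inf r$ at most by a constant factor, because any two points on different world lines are at distance at least $\inf r/\sqrt2$.

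\subsection{Light cones.}
\begin{lem}\label{lem:light}
Let $x_1,x_2$ be $\nu$-Lipschitz. Then the times $t^\pm$ exist and are unique, and the following assertions hold.
\begin{itemize}
\item[(i)] $(1-\nu)|\xi|\leq r(t')\leq(1+\nu)|\xi|$ for every $t'$ between $t$ and $t^\pm$.
\item[(ii)] The function $t^\pm_{ij}$ is increasing, has Lipschitz constant $\frac{1+\nu}{1-\nu}$, and its inverse is $t^\mp_{ji}$.
\item[(iii)] For another such pair $\tilde x_1,\tilde x_2$ we have
$$(1-\nu)|t^\pm-\tilde t^\pm|\leq|(x_i-\tilde x_i)(t)|+|(x_j-\tilde x_j)(t^\pm)|.$$
\end{itemize}
\end{lem}
\begin{proof}
The equation for $t^\pm$ is a fixed point problem for a contraction with constant $\nu$. For (i) note that $|x_i(t')-x_j(t')-\xi|\leq\nu|t'-t|+\nu|t^\pm-t'|=\nu|\xi|$. Assertions (ii) and (iii) follow by subtracting the defining equations.
\end{proof}

Let $I(t)$ be the smallest interval which contains the four times $t^\pm_{12}(t)$, $t^\pm_{21}(t)$. By (i), its length is $O(r(t))$ and $r\asymp r(t)$ on it. The same holds for the interval $I_2(t)=\bigcup_{t'\in I(t)}I(t')$.

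\subsection{The truncated problem.}
Let $V$ be the nearest point projection of $\R^3$ onto the ball $\{|v|\leq\nu\}$, and let $\rho\geq1$.

\begin{df}
A \emph{truncated solution} consists of functions $x_i,u_i,a_i$ on $\R$ such that $a_i$ is continuous, $|a_i|\leq K$, $\dot u_i=a_i$, $\dot x_i=v_i:=V(u_i)$, and \eqref{acc} holds with each term multiplied by a factor $\chi_i^\pm(t)\in[0,1]$ which equals one when $|\xi|\geq2\rho$. A term with $\xi=0$ is read as zero.
\end{df}

Every $(\nu,K)$-solution is a truncated solution. We fix $\rho$ by the next lemma.

\begin{lem}\label{lem:schauder}
If $\rho$ is large enough, then for all data there exists a truncated solution with $x_i(0)=x_i^0$ and $u_i(0)=v_i^0$.
\end{lem}
\begin{proof}
Let $\chi$ be smooth with values in $[0,1]$, equal to zero on $[0,1]$ and to one on $[2,\infty)$. Let $\mathcal K$ be the set of pairs of $1$-Lipschitz functions $a_i:\R\to\R^3$ with $|a_i|\leq K$. It is convex, and compact in the topology of locally uniform convergence. Given $a\in\mathcal K$, obtain $u_i$ and $x_i$ by integration. Let $\mathcal Ta$ be the right-hand side of \eqref{acc} with $\Phi$ replaced by $\chi(|\xi|/\rho)\Phi$.

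For $|v|,|v'|\leq\nu$ and $|a|\leq K$ the function $\chi(|\xi|/\rho)\Phi$ and its first derivatives are bounded by $C/\rho$. By Lemma \ref{lem:light}(ii) its arguments are $C$-Lipschitz in $t$. Hence $\mathcal T\mathcal K\subset\mathcal K$ for large $\rho$. By Lemma \ref{lem:light}(iii) the map $\mathcal T$ is continuous. The Schauder--Tychonoff theorem gives a fixed point.
\end{proof}

\begin{lem}\label{lem:bounds}
Every truncated solution satisfies $|a_i|\leq Cr^{-2}$. There exists $\rho_0$ such that every $(\nu,K)$-solution with $\inf r\geq\rho_0$ has Lipschitz accelerations, with $|\dot a_i|\leq Cr^{-3}$ almost everywhere.
\end{lem}
\begin{proof}
We have $|a_i(t)|\leq Cr(t)^{-2}+Cr(t)^{-1}\sup_{I(t)}|a_j|$. Together with $|a_i|\leq K$ this gives $|a_i|\leq Cr^{-1}$, and after a second use $|a_i|\leq Cr^{-2}$.

For the second assertion, freeze the positions and velocities and write \eqref{acc} as $a=\phi+\mathcal La$. Here $\phi$ comes from $\Phi^0$ and the linear operator $\mathcal L$ from $\Phi^1$. In the supremum norm $\|\mathcal L\|\leq C/\rho_0$, so $a=\sum_{n\geq0}\mathcal L^n\phi$ for large $\rho_0$. Now consider the Banach space of locally Lipschitz functions $b$ with the norm $\sup r^2|b|+\operatorname{ess\,sup}r^3|\dot b|$. By the first assertion and Lemma \ref{lem:light}, the time derivatives of $\Phi^0$ and $\Phi^1$ along the solution are $O(r^{-3})$ and $O(r^{-2})$. So in this space $\|\phi\|\leq C$ and $\|\mathcal L\|\leq C/\rho_0$, and the series converges there too.
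\end{proof}

Put $\mathcal E=m_1\gamma(v_1)+m_2\gamma(v_2)$ and let $\rho_1$ be large. We call a time $t$ \emph{regular} for a truncated solution if
\begin{equation}\label{regular}
\mathcal E(t)\leq m\gamma(\nu)+\frac m2\qquad\text{and}\qquad r(t)\geq\rho_1.
\end{equation}
At such a time $\gamma(v_i)\leq\gamma(\nu)-m/(2M)$, so $|u_i|\leq\nu-c$. By Lemma \ref{lem:bounds} the functions $u_i$ vary by $O(1/r(t))$ on $I_2(t)$. Thus, if $\rho_1$ is large, $\ddot x_i=a_i$ on $I_2(t)$ and the original equation \eqref{main} holds on $I(t)$.

\section{The weighted history norm and the cone condition.}
Consider two $(\nu,K)$-solutions with $\inf r\geq\rho_0$ and $\inf\tilde r\geq\rho_0$. Write $|\Delta x|=\max_i|x_i-\tilde x_i|$, and define $|\Delta v|$ and $|\Delta a|$ in the same way. Set
$$
h=\min\{r,\tilde r\},\qquad \tau(t)=\int_0^t\frac{dt'}{h(t')},\qquad d=\frac{|\Delta x|}{h}+|\Delta v|,\qquad \alpha=h|\Delta a|.
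$$
As $h$ is $2$-Lipschitz, $\tau$ maps $\R$ onto $\R$. The quantity $d(t)$ measures the difference of the present states. The memory variable $\eta^t$ is the difference of the accelerations in the whole past and future, as seen from time $t$, with the norm
$$
\|\eta^t\|=\sup_{t'\in\R}e^{-4|\tau(t')-\tau(t)|}\,\alpha(t').
$$
It is finite, since $\alpha\leq C/h$ by Lemma \ref{lem:bounds}.

\begin{lem}\label{lem:local}
There exists a constant $L$ such that for all $t$
\begin{equation}\label{local}
\alpha(t)\leq\frac{C}{h(t)}\sup\big\{d(t')+\alpha(t')\,:\ |\tau(t')-\tau(t)|\leq L\big\}.
\end{equation}
\end{lem}
\begin{proof}
Let $I(t)$ refer to the first solution, and let $c_0$ be a small constant. On each subinterval of $I(t)$ where $|\Delta x|\leq c_0r(t)$ we have $h\asymp r(t)$, so $\tau$ varies there by at most a constant $L$.

Suppose that $|\Delta x(t')|\geq c_0r(t)$ for some $t'\in I(t)$, and take such a $t'$ closest to $t$. Then $|\tau(t')-\tau(t)|\leq L$ and $d(t')\geq c$. So \eqref{local} follows from $\alpha\leq C/h$.

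In the opposite case $\ell:=\sup_{I(t)}|\Delta x|\leq c_0r$, where $r=r(t)$. By Lemma \ref{lem:light}(iii) we have $|t^\pm-\tilde t^\pm|+|\xi-\tilde\xi|\leq C\ell$. If $c_0$ is small, then $|\xi-\tilde\xi|\leq|\xi|/2$, and $\tilde r\asymp r$ between $t^\pm$ and $\tilde t^\pm$. Lemma \ref{lem:bounds} gives
\begin{align*}
|v_j(t^\pm)-\tilde v_j(\tilde t^\pm)|&\leq|\Delta v(t^\pm)|+Cr^{-2}\ell,\\
|a_j(t^\pm)-\tilde a_j(\tilde t^\pm)|&\leq|\Delta a(t^\pm)|+Cr^{-3}\ell.
\end{align*}
We subtract the two equations \eqref{acc} and use the homogeneity of $\Phi^0$ and $\Phi^1$ to get
$$
|\Delta a(t)|\leq C\sup_{I(t)}\big(r^{-3}|\Delta x|+r^{-2}|\Delta v|+r^{-1}|\Delta a|\big).
$$
As $h\asymp r$ on $I(t)$, this implies \eqref{local}.
\end{proof}

\begin{lem}\label{lem:cone}
If $\rho_0$ is large enough, then the cone condition $\|\eta^t\|\leq d(t)$ holds for all $t$. Moreover, for all $t,t'$,
\begin{equation}\label{lip}
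d(t')\leq2e^{4|\tau(t')-\tau(t)|}d(t),\qquad \alpha(t')\leq\frac{C}{h(t')}e^{4|\tau(t')-\tau(t)|}d(t).
\end{equation}
In particular, two such solutions with the same data coincide.
\end{lem}
\begin{proof}
We may take $t=0$, and we use $\tau$ as the variable. Since $|\dot h|\leq2$, the derivative of $d$ with respect to $\tau$ is bounded in modulus by $2d+\alpha$. Also $\alpha\leq e^{4|\tau|}\|\eta^0\|$. The Gronwall lemma yields
$$
d\leq e^{4|\tau|}\big(d(0)+\tfrac12\|\eta^0\|\big).
$$
Inserting both bounds in \eqref{local}, we find
$$
\alpha\leq\frac{Ce^{4L}}{h}\,e^{4|\tau|}\big(d(0)+2\|\eta^0\|\big).
$$
Choose $\rho_0\geq3Ce^{4L}$. Then $3\|\eta^0\|\leq d(0)+2\|\eta^0\|$, which is the cone condition. The two displayed estimates now give \eqref{lip}.
\end{proof}

We record a consequence. If $d(0)\leq c$, then
\begin{equation}\label{window}
|\Delta x|\leq Cr(0)d(0)\quad\text{and}\quad|\Delta a|\leq Cr(0)^{-2}d(0)\quad\text{on } I(0).
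\end{equation}
Indeed, $\int_{I(0)}dt/r\leq L_0$ for a constant $L_0$. As long as $|\tau|\leq2L_0+1$, estimate \eqref{lip} gives $d\leq1/4$ and hence $h\geq r/2$. By continuity $|\tau|\leq2L_0$ and $h\geq r/2$ on all of $I(0)$, and \eqref{window} follows from \eqref{lip}.

\section{Conserved quantities and radial variables.}
Throughout this section we consider a truncated solution at regular times.

\subsection{Momentum and angular momentum.}
The conservation laws below go back to \cite{Fokker,WF}. We derive them from a pointwise identity, which is proved in Appendix 1.

\begin{lem}\label{lem:reaction}
Let the points $Z$ and $\hat Z$ move along the two world lines so that $R=Z-\hat Z$ is null and future directed. Parameterize the motion by $\lambda$ so that $X=dZ/d\lambda$ and $Y=d\hat Z/d\lambda$ satisfy $R\cdot X=R\cdot Y=1$. Let $f$ be the retarded force at $Z$ and $\hat f$ the advanced force at $\hat Z$, both per unit of $\lambda$. Then
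$$
f+\hat f=\frac{d\Pi}{d\lambda},\qquad Z\wedge f+\hat Z\wedge\hat f=\frac{d\Lambda}{d\lambda},
$$
where, with $g=X\cdot Y$,
$$
\Pi=\kappa(gR-X-Y),\qquad \Lambda=\kappa\big(g\,\hat Z\wedge Z-Z\wedge Y-\hat Z\wedge X\big).
$$
\end{lem}

Let $\Pi^\pm(t)$ and $\Lambda^\pm(t)$ be these quantities for the pair of points $Z_1(t)$, $Z_2(t_{12}^\pm(t))$. Define
\begin{align}
P&=m_1U_1+m_2U_2-\frac12\sum_\pm\Big(\Pi^\pm-\int_t^{t^\pm_{12}(t)}f^\mp_{21}\,dt'\Big),\label{P}\\
J&=\sum_im_iZ_i\wedge U_i-\frac12\sum_\pm\Big(\Lambda^\pm-\int_t^{t^\pm_{12}(t)}Z_2\wedge f^\mp_{21}\,dt'\Big).\nonumber
\end{align}

\begin{lem}\label{lem:cons}
Let $\theta_\pm=1/2$. Then $P$ and $W=J\wedge P$ are constant on every interval of regular times, and
\begin{equation}\label{PW}
P=m_1U_1+m_2U_2+O(1/r),\qquad W=m_1m_2\,(0,x)\wedge U_1\wedge U_2+O(1).
\end{equation}
\end{lem}
\begin{proof}
By Lemma \ref{lem:reaction}, the derivative of the bracket in \eqref{P} is $f^\pm_{12}(t)+f^\mp_{21}(t)$. So $\dot P=0$ by \eqref{main}. In the same way $\dot J=0$, because $\dot Z_i\wedge U_i=0$.

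We have $|R|\leq Cr$ and $|X|+|Y|\leq C/r$. The forces are $O(r^{-2})$ on $I(t)$. This proves the first formula in \eqref{PW}. A translation of space-time by $B$ replaces $J$ with $J+B\wedge P$ and so does not change $W$. With the origin at $Z_2(t)$ we have $J=m_1(0,x)\wedge U_1+O(1)$, and the second formula follows.
\end{proof}

Expanding the wedge product, we see that
\begin{equation}\label{wedge}
|(0,x)\wedge U_1\wedge U_2|=\gamma(v_1)\gamma(v_2)\big(|x\times w|^2+\langle x\times w,v_1\rangle^2\big)^{1/2}\asymp|x\times w|.
\end{equation}

\subsection{Radial variables.}\label{sec:radial}
Here $\theta_\pm$ are arbitrary. Let $s$ and $\sigma$ be the proper times of the two particles, and $A_1=dU_1/ds$, $A_2=dU_2/d\sigma$. Given a regular $t$, there is exactly one $t'$ such that
$$
z=Z_1(t)-Z_2(t')\quad\text{satisfies}\quad z\cdot U_2(t')=0.
$$
Indeed, $z$ is timelike for $t'\notin[t^-_{12},t^+_{12}]$. The function $z\cdot U_2$ has opposite signs at the ends of this interval, and inside it its $\sigma$-derivative is $-1+z\cdot A_2=-1+O(1/r)$.

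Whenever we use these variables, $U_1,A_1$ are evaluated at $t$ and $U_2,A_2$ at $t'$, and a prime on a function denotes $d/ds$. We define the Poincar\'e invariants
$$
D=\sqrt{-z\cdot z},\qquad \Gamma=U_1\cdot U_2,\qquad y=-z\cdot U_1,\qquad p=y/D.
$$
Since $z\cdot U_2=0$, we have $D\asymp|z|\asymp r(t)$. A \emph{normal frame} at $s$ is an inertial frame in which the second particle is at rest at the origin of space-time, $z=(0,D,0,0)$, and the first particle has the velocity $\bar v=(\bar v^1,\bar v^2,0)$ with $\bar v^2\geq0$. The passage to it has linear part bounded by $C$, and
\begin{equation}\label{barv}
\Gamma\bar v^1=p,\qquad \Gamma\bar v^2=\sqrt{\Gamma^2-1-p^2}.
\end{equation}
The next lemma is proved in Appendix 2.

\begin{lem}\label{lem:coulomb}
We have
$$
A_1=\frac{\kappa(\Gamma z+yU_2)}{m_1D^3}+E_1,\qquad A_2=-\frac{\kappa\Gamma z}{m_2D^3(1+p^2)^{3/2}}+E_2,\qquad |E_i|\leq CD^{-3}.
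$$
Next, take one such configuration on each of two $(\nu,K)$-solutions for which $\inf r$ is large enough. If $\epsilon:=|D-\tilde D|/D+|\bar v-\tilde{\bar v}|\leq c$, then the components in the respective normal frames satisfy $|D^2E_i-\tilde D^2\tilde E_i|\leq C\epsilon/D$.
\end{lem}

Differentiating $z\cdot U_2=0$ and the definitions, we obtain
\begin{gather}
\sigma'=\frac{\Gamma}{1-z\cdot A_2},\qquad D'=p,\nonumber\\
y'=\sigma'\Gamma-1-z\cdot A_1,\qquad \Gamma'=A_1\cdot U_2+\sigma'\,U_1\cdot A_2.\label{exact}
\end{gather}
Put $b=\frac1{m_1}+\frac{\Gamma^2}{m_2(1+p^2)^{3/2}}$. By Lemma \ref{lem:coulomb},
\begin{equation}\label{radial}
y'=\Gamma^2-1+\frac{\kappa\Gamma b}{D}+G_1,\qquad \Gamma'=\frac{\kappa by}{D^3}+G_2,
\end{equation}
with $|G_1|\leq CD^{-2}$ and $|G_2|\leq CD^{-3}$. In the situation of the second part of that lemma,
\begin{equation}\label{Glip}
|G_1-\tilde G_1|\leq C\epsilon D^{-2},\qquad|G_2-\tilde G_2|\leq C\epsilon D^{-3}.
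\end{equation}

\section{Global existence and uniqueness.}
\begin{lem}\label{lem:apriori}
For every sufficiently large $\rho_1$ there exists $\delta>0$ with the following property. If the data of a truncated solution satisfy (1) and (2), then all times are regular. If $\kappa>0$, then also $D''\geq cD^{-2}$ and $\int_\R r^{-2}dt<\infty$.
\end{lem}
\begin{proof}
For small $\delta$ both inequalities \eqref{regular} are strict at $t=0$. By time reversal it suffices to consider $t\geq0$. We assume that $[0,T]$ consists of regular times and show that both inequalities are strict at $T$. The first assertion then follows by continuity.

\textbf{Step 1. Case (a).} By Lemma \ref{lem:cons}, $\mathcal E(T)=\mathcal E(0)+O(1/\rho_1)$. This gives the first strict inequality if $\rho_1$ is large. By the same lemma and \eqref{wedge},
$$
2r(T)\geq|x\times w|(T)\geq c/\delta-C.
$$
This gives the second one if $\delta$ is small.

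\textbf{Step 2. Convexity for $\kappa>0$.} By \eqref{barv}, $p^2\leq\Gamma^2-1$. So \eqref{radial} yields, for large $\rho_1$ and a constant $c_1>0$,
$$
D''=\frac{y'-p^2}{D}\geq\frac{\kappa\Gamma b}{D^2}+\frac{G_1}{D}\geq\frac{c_1}{D^2}.
$$
Let $D_0$ be the minimum of $D$ over our interval. The function $\frac12p^2+c_1/D$ is nonincreasing before the point of minimum, where $p\leq0$, and nondecreasing after it. Hence it is everywhere at least $c_1/D_0$, and
\begin{equation}\label{integral}
\int D^{-2}ds\leq2\int_{D_0}^\infty\frac{dD}{D^2\sqrt{2c_1(1/D_0-1/D)}}\leq CD_0^{-1/2}\leq C\rho_1^{-1/2}.
\end{equation}
As $|a_i|\leq Cr^{-2}$, we get $\mathcal E(T)=\mathcal E(0)+O(\rho_1^{-1/2})$, and the first strict inequality follows. It remains to show that $D_0\to\infty$ as $\delta\to0$.

\textbf{Step 3. Cases (b) and (c).} In case (c) we have $p(0)^2\leq\Gamma(0)^2-1\leq C(|w^0|+1/|x^0|)^2\leq C\delta$. Therefore $c_1/D_0\leq\frac12p(0)^2+c_1/D(0)\leq C\delta$.

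In case (b) consider $\Omega=z\wedge U_1\wedge U_2$. By Lemma \ref{lem:coulomb},
$$
\Omega'=z\wedge E_1\wedge U_2+\sigma'\,z\wedge U_1\wedge E_2=O(D^{-2}).
$$
By \eqref{integral}, $\Omega$ changes by $O(1)$. At $t=0$ we have $z=(0,x^0)-t'\dot Z_2(t')+O(1)$ and $U_2(t')=U_2(0)+O(1/r)$. So $|\Omega(0)|\geq c/\delta-C$ by \eqref{wedge}. Since $|\Omega|\leq CD$, we conclude that $D_0\geq c/\delta-C$.

The assertions for $\kappa>0$ were obtained in Step 2, with bounds independent of $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\rho_1\geq\rho_0$ and $\delta$ as in Lemma \ref{lem:apriori}. For the truncated solution from Lemma \ref{lem:schauder} all times are regular, so it is a $(\nu,K)$-solution. Any $(\nu,K)$-solution with the same data is a truncated solution. It therefore has $\inf r\geq\rho_1$, and Lemma \ref{lem:cone} gives uniqueness.

Finally, apply \eqref{lip} with $t'=t$ to time translates of two of these solutions. We get $|\Delta a|\leq Ch^{-2}d$. So the accelerations are a locally Lipschitz function of the positions and velocities.
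\end{proof}

\section{The phase portrait.}
In this section we consider a solution from Theorem \ref{thm:main}. In Lemmas \ref{lem:two}--\ref{lem:energy} we assume that $\kappa<0$, so that $\theta_\pm=1/2$. By decreasing $\delta$ we can make $\inf r$ as large as we need. In particular Lemma \ref{lem:cone} applies in every normal frame.

Let $\Theta_s$ be the Poincar\'e map which, in a normal frame at $s$, is given by
$$
(t,x^1,x^2,x^3)\mapsto(-t,x^1,-x^2,-x^3).
$$
It takes our solution to a solution. The data of the latter in this frame are the same, except that $\bar v^1$ changes sign.

\subsection{Turning points.}
\begin{lem}\label{lem:two}
If $y$ has two zeros, then $D$ is periodic and the conclusion of Theorem \ref{thm:portrait}(iii) holds.
\end{lem}
\begin{proof}
If $y(s_k)=0$, then $\bar v^1=0$ at $s_k$. By uniqueness $\Theta_{s_k}$ maps each world line onto itself, and on the first one it acts by $s\mapsto2s_k-s$. For two zeros $s_1<s_2$ the map $\mathcal G=\Theta_{s_2}\Theta_{s_1}$ preserves the orientation, the direction of time and both world lines. It shifts $s$ by $2(s_2-s_1)$. So $D$ is periodic.

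The linear part of $\mathcal G$ preserves the closed convex hull of the values of $U_1$. This is a compact convex set of future timelike vectors, so it contains a fixed vector. In the rest frame of that vector $\mathcal G(t,x)=(t+T,Qx+B)$ with $T>0$ and $Q\in SO(3)$. After a spatial translation we have $QB=B$. Then $B/T$ is the mean velocity of the particles, so $|B|<T$. The boost with velocity $B/T$ commutes with $Q$ and removes $B$.
\end{proof}

\begin{lem}\label{lem:osc}
If $y\neq0$ for all large $s$, then $D\to\infty$ as $s\to\infty$.
\end{lem}
\begin{proof}
Otherwise $D$ converges monotonically to a finite limit, and $y=DD'$ is integrable near infinity. By \eqref{exact} and Lemma \ref{lem:bounds}, $y'$ is bounded and Lipschitz there. It follows that $y\to0$ and $y'\to0$. From now on $s$ is large. By \eqref{radial} and \eqref{barv},
$$
\Gamma^2-1\asymp D^{-1},\qquad b=\mu^{-1}+O(D^{-1}),\qquad |\bar v^1|\leq\bar v^2\asymp D^{-1/2}.
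$$

\textbf{Step 1. The remainders.} Compare the solution with its image under $\Theta_s$. The quantities $D,\Gamma,b$ are the same for both, while $y$ and $\Gamma'$ change sign. So $G_2$ changes sign. Estimate \eqref{Glip} with $\epsilon=2|\bar v^1|$ gives
$$
|G_2|\leq C|y|D^{-4},\qquad\text{whence}\qquad|\Gamma'|\leq C|y|D^{-3}.
$$
Since $p'=y'/D-py/D^2$, formulas \eqref{barv} imply
$$
|p'|+|\bar v'|+|(\Gamma b)'|\leq C\big(|p'|+D^{1/2}|\Gamma'|\big)\leq C\big(|y'|D^{-1}+|y|D^{-5/2}\big).
$$
Next apply \eqref{Glip} to the configurations of our solution at two close values of $s$. Almost everywhere we get
$$
|G_1'|\leq CD^{-2}\big(|D'|/D+|\bar v'|\big)\leq C\big(|y|D^{-4}+|y'|D^{-3}\big).
$$

\textbf{Step 2. Oscillation.} We differentiate the first equation in \eqref{radial} and use the second one. With $\omega^2=|\kappa|/(\mu D^3)$ this gives
\begin{align*}
y''&=2\Gamma\Gamma'-\frac{\kappa\Gamma by}{D^3}+\frac{\kappa(\Gamma b)'}{D}+G_1'=\frac{\kappa\Gamma by}{D^3}+O\big(|y|D^{-7/2}+|y'|D^{-2}\big)\\
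&=-\omega^2y+O(D^{-1/2})\big(\omega^2|y|+\omega|y'|\big).
\end{align*}
As $\inf D$ is large, the locally Lipschitz function $k=-y'/y$ satisfies $k'\geq\frac12(k^2+\omega^2)$. The function $\omega$ is bounded away from zero, so $k$ blows up in finite time. This contradicts $y\neq0$.
\end{proof}

\subsection{The energy criterion.}
\begin{lem}\label{lem:energy}
If $\Gamma-1\leq C_0/D$ at some $s$, then, with a constant that also depends on $C_0$,
$$
P\cdot P=M^2+2M\Big(\mu(\Gamma-1)+\frac\kappa D\Big)+O(D^{-3/2}).
$$
\end{lem}
\begin{proof}
With the notation of Section \ref{sec:radial}, write $P=m_1U_1+m_2U_2+S$. Then $S=O(1/D)$ and $U_1-U_2=O(D^{-1/2})$. Hence
$$
P\cdot P=M^2+2m_1m_2(\Gamma-1)+2M\,U_2\cdot S+O(D^{-3/2}).
$$
The forces $f^\pm_{21}$ are orthogonal to the current four-velocity of the second particle, which on $I(t)$ differs from $U_2$ by $O(1/D)$. So the integrals in \eqref{P} contribute $O(D^{-2})$ to $U_2\cdot S$. The same holds for the change of $m_2U_2$ between $t'$ and $t$.

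In $\Pi^\pm$ the null vector $R$ equals $z$ or $-z$, plus a multiple of $U_2$, plus $O(1)$. Thus $R\cdot U_2=D+O(1)$, and both $X$ and $Y$ equal $U_2/D+O(D^{-3/2})$. This gives $U_2\cdot\Pi^\pm=-\kappa/D+O(D^{-3/2})$, and so $U_2\cdot S=\kappa/D+O(D^{-3/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:portrait}]
Let $\kappa>0$. By Lemma \ref{lem:apriori} the accelerations are integrable. The function $D$ is convex, and it cannot be bounded on a half-line because $D''\geq cD^{-2}$. This proves (i).

Let $\kappa<0$. If $y$ has at most one zero, then $r\to\infty$ in both directions of time, by Lemma \ref{lem:osc} and time reversal. As $(m_1U_1+m_2U_2)\cdot(m_1U_1+m_2U_2)\geq M^2$, formula \eqref{PW} gives $P\cdot P\geq M^2$.

If $y$ has two zeros, then Lemma \ref{lem:two} applies. At a maximum of $D$ we have $y'\leq0$, so \eqref{radial} gives $2\mu(\Gamma-1)\leq|\kappa|/D+O(D^{-2})$. By Lemma \ref{lem:energy},
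$$
P\cdot P\leq M^2-M|\kappa|/D+O(D^{-3/2})<M^2.
$$
The two cases are exhaustive, and they are distinguished by the sign of $P\cdot P-M^2$. This proves (ii) and (iii).
\end{proof}

\begin{rem}\label{rem:kepler}
Let $\kappa<0$ and $\theta_\pm=1/2$. Take the data of a Kepler ellipse, that is, $x^0\times w^0\neq0$ and $H_0:=\frac12\mu|w^0|^2+\kappa/|x^0|<0$. Fix $\nu$ with $m\gamma(\nu)>M$. For large $\lambda$ the data $(\lambda x_i^0,\lambda^{-1/2}v_i^0)$ satisfy (1) and (2)(a). For them $D\sim\lambda|x^0|$ and $2(\Gamma-1)\sim|w^0|^2/\lambda$ at $t=0$. By Lemma \ref{lem:energy}, $P\cdot P-M^2\sim2MH_0/\lambda<0$, so the solution is bound. Also $y=\lambda^{1/2}\langle x^0,w^0\rangle+O(1)$ at $t=0$. So $D$ is not constant, and the orbit is not circular, if $\langle x^0,w^0\rangle\neq0$.
\end{rem}

\section{Global existence for many charges.}\label{sec:N}
We prove Theorem \ref{thm:N}, with $\nu=1/2$ and $K=1$. Lemma \ref{lem:light} applies to each pair of particles. Write $r_{ij}=|x_i-x_j|$, $n_{ij}=(x_i-x_j)/r_{ij}$ and $\varepsilon=H(0)$. Let $a^C_{ij}=e_ie_jn_{ij}/(m_ir_{ij}^2)$ be the Coulomb acceleration, and let $a^L_{ij}$ be the $j$-th summand in \eqref{acc}. The functional in Step 2 is a particle version of the interaction Morawetz functional of \cite{CKSTT}.

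\textbf{Step 1. Approximate solutions.} Fix $T>0$. Take a $1$-Lipschitz function $\zeta:\R\to[0,1]$ equal to one on $[-T,T]$ and to zero outside $[-T-1,T+1]$. Take a continuous function $\psi:[0,\infty]\to[0,1]$ equal to one on $[0,3/2]$ and to zero on $[2,\infty]$. Define $\mathcal K$, $\chi$, $u_i$ and $x_i$ as in Lemma \ref{lem:schauder}, now for $N$ particles, and put
$$
(\mathcal Ta)_i=\sum_{j\neq i}\chi(r_{ij}/\rho)\big(a^C_{ij}+\beta\zeta\,(a^L_{ij}-a^C_{ij})\big),\qquad \beta=\psi\Big(\varepsilon^{-1}\max_{|t|\leq T+1}H(t)\Big).
$$
Here $H$ is computed with $u_i$ in place of $v_i$. The number $\beta$ depends continuously on $a$. As in Lemma \ref{lem:schauder}, the map $\mathcal T$ has a fixed point in $\mathcal K$ if $\rho$ is a large constant, independent of $T$ and $\varepsilon$.

Wherever $H\leq2\varepsilon$ we have
\begin{equation}\label{small}
|u_i|\leq C\sqrt\varepsilon,\qquad r_{ij}\geq c/\varepsilon,
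\end{equation}
so for small $\varepsilon$ the truncations $V$ and $\chi$ are inactive there. If $\beta=0$, then the fixed point is the Coulomb orbit. In that case $H\equiv\varepsilon$ and $\beta=1$, a contradiction. Thus $H\leq2\varepsilon$ for $|t|\leq T+1$. Outside this interval the motion is a Coulomb motion, so $H\leq2\varepsilon$ on $\R$.

\textbf{Step 2. Integral estimates.} Put $g_i=a_i-\sum_ja_{ij}^C$ and
\begin{gather*}
\mathcal I=\int_\R\sum_{i<j}r_{ij}^{-2}\,dt,\qquad \mathcal J=\int_\R\sum_i|g_i|\,dt,\\
\mathcal M=\sum_{i<j}m_im_j\langle n_{ij},v_i-v_j\rangle.
\end{gather*}
The integral $\mathcal J$ is finite, since the $g_i$ have compact support. Let $N_i=\sum_{j\neq i}m_jn_{ij}$. As $\langle\dot n_{ij},v_i-v_j\rangle\geq0$, we have
$$
\dot{\mathcal M}\geq\sum_im_i\langle a_i,N_i\rangle\geq\sum_{i<k}\frac{e_ie_k}{r_{ik}^2}\langle n_{ik},N_i-N_k\rangle-C\sum_i|g_i|.
$$
For $j\neq i,k$ the convexity of $|\cdot-x_j|$ gives $\langle n_{ik},n_{ij}-n_{kj}\rangle\geq0$. Hence $\langle n_{ik},N_i-N_k\rangle\geq m_i+m_k$. Since $|\mathcal M|\leq C\sqrt\varepsilon$, integration yields
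\begin{equation}\label{morawetz}
\mathcal I\leq C\sqrt\varepsilon+C\mathcal J<\infty.
\end{equation}
By \eqref{small} we have $|\xi-(x_i-x_j)|\leq C\sqrt\varepsilon\,r_{ij}$, and therefore
$$
|a^L_{ij}-a^C_{ij}|\leq C\sqrt\varepsilon\,r_{ij}^{-2}+C\varepsilon\sum_\pm|a_j(t_{ij}^\pm)|.
$$
We integrate, using Lemma \ref{lem:light}(ii) and $\int|a_j|\,dt\leq C\mathcal I+\mathcal J$. The result is $\mathcal J\leq C\sqrt\varepsilon\,\mathcal I+C\varepsilon\mathcal J$. For small $\varepsilon$ this and \eqref{morawetz} give $\mathcal I\leq C\sqrt\varepsilon$ and $\mathcal J\leq C\varepsilon$. Since $\dot H=\sum_im_i\langle v_i,g_i\rangle$, we obtain
$$
|H(t)-\varepsilon|\leq C\varepsilon^{3/2}\leq\varepsilon/2.
$$
So $\beta=1$, and \eqref{acc} holds on $[-T,T]$.

\textbf{Step 3. The limit.} As $T\to\infty$, a subsequence of the fixed points converges in $\mathcal K$. By Lemma \ref{lem:light}(iii) and \eqref{small}, the limit solves \eqref{acc} on $\R$, and it has $H\leq\frac32\varepsilon$. By the Fatou lemma its accelerations and the functions $r_{ij}^{-2}$ are integrable. So the velocities converge. As $r_{ij}$ is Lipschitz, also $r_{ij}\to\infty$. \qed

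\section{Appendix 1: Action and reaction.}
We prove Lemma \ref{lem:reaction}. A prime denotes $d/d\lambda$ here. Differentiation of $R\cdot R=0$ gives $R\cdot dZ=R\cdot d\hat Z$. This form is positive, and we take it as $d\lambda$. So the required parameter exists, and $X,Y$ are of class $C^1$. Differentiating $R\cdot Y=1$ and $R\cdot X=1$, with $R'=X-Y$, we find
$$
R\cdot Y'-Y\cdot Y=-g,\qquad R\cdot X'+X\cdot X=g.
$$
In \eqref{LW} only the source point is varied. For the retarded force the derivative of $R$ is then $-Y$, and the bracket equals
$$
R\wedge Y'-(R\cdot Y'-Y\cdot Y)\,R\wedge Y=R\wedge Y'+g\,R\wedge Y.
$$
The quotient in \eqref{LW} is even in $R$. So for the advanced force we may use the same $R$, whose derivative is now $X$, and the bracket equals
$$
R\wedge X'-(R\cdot X'+X\cdot X)\,R\wedge X=R\wedge X'-g\,R\wedge X.
$$
Applying these to $X$ and $Y$, respectively, we obtain
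\begin{align*}
f&=\kappa\big[(X\cdot Y'+g^2)R-Y'-gY\big],\\
\hat f&=\kappa\big[(X'\cdot Y-g^2)R-X'+gX\big].
\end{align*}
The sum is $\kappa[g'R+g(X-Y)-X'-Y']=\Pi'$. Next, $Z\wedge R=\hat Z\wedge R=\hat Z\wedge Z$, so
$$
Z\wedge f+\hat Z\wedge\hat f=\kappa\big[g'\,\hat Z\wedge Z+g(Y\wedge Z+\hat Z\wedge X)-Z\wedge Y'-\hat Z\wedge X'\big].
$$
This equals $\Lambda'$, because $X\wedge Y+Y\wedge X=0$. \qed

\section{Appendix 2: Comparison with uniform motion.}
We prove Lemma \ref{lem:coulomb}. First let the source move along a straight line with four-velocity $U$, and let $z_0$ join any point of that line to the field point. Then \eqref{LW} gives the same force for both signs. Its value per unit of proper time, on a particle with four-velocity $U_i$, is
$$
\kappa\,\frac{(z_0\wedge U)U_i}{\big((z_0\cdot U)^2-z_0\cdot z_0\big)^{3/2}}.
$$
The choices $(z_0,U,U_i)=(z,U_2,U_1)$ and $(-z,U_1,U_2)$ give the leading terms of $m_1A_1$ and $m_2A_2$.

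For the true world lines we work in the normal frame, where both points of the configuration have time coordinate zero. Fix $i\neq j$ and a sign, and put $t_*=t_{ij}^\pm(0)$. The arc of the $j$-th world line between the times $0$ and $t_*$ is the image of an arc over $I_2(t)$. So $|a_j|\leq CD^{-2}$ on it, and $|t_*|\leq CD$. Define
$$
q=\Big(-\frac1D\int_0^{t_*}t\,a_j(t)\,dt,\ \int_0^{t_*}a_j(t)\,dt,\ Da_j(t_*)\Big),\qquad |q|\leq C/D.
$$
The tangent line to the $j$-th world line at $t_*$ has the velocity $v_j(0)+q_2$, and at time zero it passes through $x_j(0)+Dq_1$. It meets the relevant half of the light cone of $Z_i(0)$ at the same point as the world line does, and this point depends smoothly on the line. The force depends only on the tangent line and on $a_j(t_*)=q_3/D$.

By homogeneity, the corresponding contribution to $D^2A_i$ is therefore $\theta_\pm\Psi^\pm(\bar v,q)$, where $\Psi^\pm$ is a fixed function, smooth near $\{|\bar v|\leq1-c\}\times\{0\}$. The value $\Psi^\pm(\bar v,0)$ corresponds to uniform motion. Thus
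\begin{equation}\label{Psi}
D^2E_i=\sum_\pm\theta_\pm\big(\Psi^\pm(\bar v,q^\pm)-\Psi^\pm(\bar v,0)\big)=O(1/D).
\end{equation}

For the second assertion, write each of the two solutions in its own normal frame. We obtain two $(\nu',K')$-solutions with large $\inf r$, to which Lemmas \ref{lem:bounds} and \ref{lem:cone} apply. Their data satisfy $d(0)\leq C\epsilon$. By \eqref{window} and Lemma \ref{lem:light}(iii),
$$
|\Delta a|\leq C\epsilon D^{-2}\ \text{ on } I(0),\qquad|t_*-\tilde t_*|\leq C\epsilon D.
$$
Between $t_*$ and $\tilde t_*$ we have $|\tilde a_j|\leq CD^{-2}$ and $|\dot{\tilde a}_j|\leq CD^{-3}$. It follows that $|q-\tilde q|\leq C\epsilon/D$. Finally, \eqref{Psi} gives
$$
|D^2E_i-\tilde D^2\tilde E_i|\leq C\sum_\pm\big(|q^\pm-\tilde q^\pm|+|q^\pm|\,|\bar v-\tilde{\bar v}|\big)\leq C\epsilon/D.\qquad\qed
$$

\end{document}
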